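\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\renewcommand{\H}{{\mathfrak H}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\len}{\mathrm{len}}

\begin{document}

\title{The ortholength spectrum of a hyperbolic manifold of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the geodesic segments $\alpha$ with $\cosh\len(\alpha)\le X$ which join two closed geodesics orthogonally in a hyperbolic $n$-manifold of finite volume. A relative trace formula gives the main term in terms of periods. For large $n$ we show that the remainder is $O(X^{n-7/3+\eps})$, and $O(X^{n-5/2+\eps})$ in mean square, where $\eps=O(n^{-1/5})$. The manifold need not be arithmetic or generic. These exponents fall below $n-2$, which is a barrier in the lattice point problem. Arithmetic examples show that $n-5/2$ is best possible.
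\end{abstract}

\maketitle

\section{Introduction}

Let $\H$ be hyperbolic $n$-space, $\Gamma$ a torsion-free lattice of orientation preserving isometries and $M=\Gamma\bs\H$. Put $d=n-1$. Fix primitive closed geodesics $C_1$ and $C_2$ on $M$, which may coincide and need not be simple. Let $\mathcal O$ be the set of geodesic segments of positive length which run from $C_1$ to $C_2$ and meet both at right angles. Their lengths form the {\em ortholength spectrum} (cf.\ \cite{Bas}). We write
\[ y_\alpha=\cosh\len(\alpha),\qquad N(X)=\#\{\alpha\in\mathcal O: y_\alpha\le X\}. \]

For a compact surface, Martin, McKee and Wambach \cite{MMW} used a relative trace formula to relate the ortholengths to the periods $P_i(\phi)=\int_{C_i}\phi$ of Laplace eigenfunctions. They asked how precise the resulting asymptotics can be made. We take up this question for $N(X)$ in large dimension.

Below $d^2/4$ the spectrum of $M$ consists of finitely many eigenvalues $s_j(d-s_j)$ with $d/2<s_j\le d$; see \cite{LaP}. Let $\phi_j$ be corresponding real orthonormal eigenfunctions. The main term for $N(X)$ is
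\begin{equation}\label{main}
N_0(X)=\sum_{s_j>d-3/2}
\frac{2^{s_j}\pi^{d/2-1}\,\Gamma(s_j-\frac d2)\,\Gamma(\frac{s_j+1}2)^2}{\Gamma(s_j+1)\,\Gamma(\frac{s_j}2)^2}\,
P_1(\phi_j)P_2(\phi_j)X^{s_j},
\end{equation}
and our subject is the remainder $E(X)=N(X)-N_0(X)$.

\medskip
We begin with what is known. For surfaces, Good \cite{Good} obtained the remainder $O(X^{2/3})$. Lekkas and Petridis \cite{LeP} reproved this with a relative trace formula and obtained $O(X^{1/2}\log X)$ in mean square. In higher dimensions, asymptotics for counts of this kind come from mixing of the geodesic flow, as in Oh--Shah \cite{OS} and Parkkonen--Paulin \cite{PP}. Exponential mixing saves a small power of $X$.

More is known about the model problem in which $C_1$ and $C_2$ are points. There Lax and Phillips \cite{LaP} obtained the exponent $n-2+\frac2{n+1}$, up to logarithms. This cannot be lowered much, since Phillips and Rudnick \cite{PR} observed that the remainder is $\Omega(X^{n-2})$ for certain arithmetic groups with $n\ge4$. Recently Chatzakos and Dimakis \cite{CD} proved square root cancellation for almost every centre, and Voskou \cite{Vos} did the same for the distances from almost every point to a closed geodesic on a surface. These arguments average over a point, and so do not apply to a pair of closed geodesics. We know of no published bound for $E(X)$ with an exponent below that of Lax and Phillips.

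\medskip
We will see that closed geodesics behave better than points. Our main result (Theorem \ref{thm1}) is that, for every $M$, $C_1$ and $C_2$ with $n$ large,
\begin{equation}\label{intro1}
E(X)\ll X^{n-\frac73+O(n^{-1/5})}
\end{equation}
and
\begin{equation}\label{intro2}
\Big(\frac1X\int_X^{2X}|E(y)|^2\,dy\Big)^{1/2}\ll X^{n-\frac52+O(n^{-1/5})}.
\end{equation}
The constants in the exponents are absolute. We also construct arithmetic examples for which the left side of (\ref{intro2}) is $\Omega(X^{n-5/2})$ (Theorem \ref{thm2}). So the exponent in (\ref{intro2}) is asymptotically optimal.

The examples suggest a way to read these exponents. In them $E(X)$ resembles $X^{n-3}\Delta(X^2)$, where $\Delta$ is the remainder in a divisor problem. Then (\ref{intro1}) corresponds to Voronoi's exponent $\frac13$ for $\Delta$, and (\ref{intro2}) to the mean square exponent $\frac14$. Those classical results rest on Poisson summation, which is not available for a general $\Gamma$.

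\medskip
The proof estimates the sums $\sum_{y_\alpha\asymp X}e(\tau y_\alpha/X)$, where $e(t)=e^{2\pi it}$, for $\tau$ up to about $X^{3/2}$. Small $\tau$ is treated in Section \ref{secrtf} by the relative trace formula; see \cite{Tsu}, \cite{Su} for related formulas in higher dimensions. For larger $\tau$ we cut each segment in two, which turns the sum into a bilinear form, and apply H\"older's inequality with an exponent comparable to $n$. Bilinear forms have been obtained from group elements in this way in \cite{BK}, for instance, and the passage to a counting problem by H\"older's inequality is familiar from the methods of Vinogradov and of Bombieri--Iwaniec \cite{BI}. One step (Lemma \ref{deplem}) borrows the splitting into high and low frequencies from \cite{GSW}.

The gain over $n-2$ comes from the fact that a geodesic spans a plane in $\R^{n+1}$, while a point spans only a line. To use this we need the planes of the lifts of $C_1$ to be in general position, and this can fail. If a closed totally geodesic hypersurface meets $C_1$ orthogonally, then very many of these planes share a vector. The main new idea, in Section \ref{secgeo}, is that such a failure can occur only at a bounded number of places along a typical lift. We therefore cut each segment at a stopping time, after it has left the hyperplanes attached to those places. The moments are estimated in Section \ref{secest}, and the examples are in Section \ref{secex}.

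Our method says nothing about surfaces, and the dimension it requires is very large. We also do not know the best exponent in (\ref{intro1}). For non-uniform lattices it is now confined, asymptotically, between $n-\frac52$ and $n-\frac73$.

\section{The relative trace formula}\label{secrtf}

\subsection{The setup}
We realize $\H$ as the upper sheet of $\ip xx=1$ in $\R^{n+1}$, where $\ip xy=x_0y_0-x_1y_1-\dots-x_ny_n$. Then $\ip xy=\cosh\dist(x,y)$ on $\H$. A base point $x\in\H$ gives the Euclidean norm
\[ |w|^2=|w|_x^2=2\ip xw^2-\ip ww . \]
Lengths and distances in $\R^{n+1}$ refer to this norm.

Write an oriented geodesic line $\ell$ as $p(s)=p\cosh s+u\sinh s$, where $p$ is its closest point to $x$. We call $h=\ip xp$ its {\em height}, and put
\[ \omega=p/h,\qquad V=\R u+\R\omega . \]
The vectors $u$ and $\omega$ are orthogonal, $|u|=1$, $1\le|\omega|\le2$ and $\ip x\omega=1$.

\begin{lem}\label{seplem}
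Consider the lifts of $C_i$ of height $\asymp K$, where $K\ge1$. Uniformly in $x$, the number with $\omega$ in a given ball of radius $\rho$ is $O((1+\rho K)^d)$. For $1/K\le\rho\le1$, the number with $\omega$ within $O(\rho)$ of a given subspace of codimension $j$ is $O(K^d\rho^{j-2})$.
\end{lem}

\begin{proof}
Since $C_i$ is compact, every unit ball in $\H$ meets $O(1)$ of its lifts. The points $p$ in the first statement lie in a union of $O((1+\rho K)^d)$ unit balls. For the second statement, cover the relevant part of the subspace by $O(\rho^{j-n-1})$ balls of radius $\rho$.
\end{proof}

In particular $N(X)\ll X^d$. If $q(t)=q\cosh t+v\sinh t$ is a second line, then
\begin{equation}\label{twolines}
\begin{gathered}
\ip{p(s)}{q(t)}=\frac12\sum_\pm\big(A_\pm\cosh(s\pm t)+B_\pm\sinh(s\pm t)\big),\\
A_\pm=\ip pq\pm\ip uv,\qquad B_\pm=\ip uq\pm\ip pv .
\end{gathered}
\end{equation}

\subsection{The geometric side}
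For $\Re z>d$ consider
\[ G(z)=\int_{C_1}\int_{C_2}\sum_{\gamma\in\Gamma}\ip x{\gamma x'}^{-z}\,dx'\,dx . \]
This unfolds to a sum of orbital integrals over $\Gamma_1\bs\Gamma/\Gamma_2$, where $\Gamma_i$ is the stabilizer of a lift of $C_i$. Finitely many double cosets give lines which coincide or cross. Since two axes in a discrete group cannot share exactly one endpoint, the others correspond to the segments $\alpha\in\mathcal O$. Measuring $s$ and $t$ from the ends of $\alpha$, its orbital integral is
\[ \iint_{\R^2}(y_\alpha\cosh s\cosh t+c_\alpha\sinh s\sinh t)^{-z}\,ds\,dt,\qquad |c_\alpha|\le1 . \]
Each orbital integral is holomorphic, and bounded in vertical strips, for $\Re z>0$. Expand the integrand in $c_\alpha/y_\alpha$. The linear term is odd in $s$, so the integral is
\[ b(z)^2y_\alpha^{-z}+O(|z|^2y_\alpha^{-\Re z-2}),\qquad
b(z)=\int_\R\frac{ds}{\cosh^zs}=\frac{\sqrt\pi\,\Gamma(\frac z2)}{\Gamma(\frac{z+1}2)} . \]
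Thus, with $Z(z)=\sum_\alpha y_\alpha^{-z}$,
\begin{equation}\label{geoside}
G(z)=b(z)^2Z(z)+G_1(z),
\end{equation}
where $G_1$ is holomorphic, and $O(|z|^2)$ in vertical strips, for $\Re z>d-2$.

\subsection{The spectral side}
The Selberg transform of $\ip x{x'}^{-z}$ at the eigenvalue $s(d-s)$ is
\[ h_z(s)=2^{z-1}\pi^{d/2}\,\frac{\Gamma(\frac{z-s}2)\,\Gamma(\frac{z-d+s}2)}{\Gamma(z)}, \]
as one sees by integrating against a power of the last coordinate in the upper half space. Hence $G(z)$ is $\sum_jh_z(s_j)P_1(\phi_j)P_2(\phi_j)$ plus the integral of $h_z(\frac d2+ir)$ against a measure on $r\ge0$. By the local Weyl bound, the total variation of this measure on $[0,R]$ is $O((1+R)^n)$.

For $\frac d2+1\le\Re z\le d+1$, Stirling's formula shows that $h_z(\frac d2+ir)$ is bounded, and decays exponentially for $r\ge2|\Im z|$. So $G$ continues to this strip with finitely many poles, all real, and is $O(|z|^n)$ for $|\Im z|\ge1$. It is bounded on $\Re z=d+1$. If $n\ge7$, the Phragm\'en--Lindel\"of principle gives $G(z)\ll|z|^7$ for $\Re z\ge d-2$ and $|\Im z|\ge1$.

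Now $b(z)^{-2}\ll|z|$, so by (\ref{geoside}) the function $Z$ is $O(|z|^8)$, away from its poles, in vertical strips inside $\Re z>d-2$. The only poles there are at the $s_j$. Apply Mellin inversion and move the contour to a line between $d-2$ and $d-\frac32$. The residues give (\ref{main}), and we obtain the following.

\begin{prop}\label{smooth}
If $n\ge7$ and $f$ is smooth and supported in $[\frac12,2]$, then
\[ \sum_{\alpha\in\mathcal O}f(y_\alpha/X)=\int f(y/X)\,dN_0(y)+O\big(X^{d-3/2}\|f\|_{C^{10}}\big). \]
\end{prop}

\section{Geometry of the lifts}\label{secgeo}

\subsection{Balls in the normal bundle}
Fix $0<\eps<\frac1{10}$, let $X$ be large, and put
\[ I=\lceil100\eps^{-2}\rceil,\qquad \eta=X^{-1/(2I+8)},\qquad \delta=\eta^{30/\eps},\qquad L=\lceil20/\eps\rceil . \]
Then $\eta^{I+4}=X^{-1/2}$ and $\eta^{10}\delta\ge X^{-\eps}$. We assume $n\ge C_0\eps^{-5}$, with an absolute constant $C_0$ so large that
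\begin{equation}\label{nlarge}
\eta^{\eps n/5}\le X^{-1000/\eps^2}.
\end{equation}
From now on implied constants may depend on $M$, $C_1$, $C_2$ and $\eps$. Those which occur in exponents are absolute.

Let $\N$ be the unit normal bundle of $C_1$, a compact manifold of dimension $d$. For each $K=\eta^{-i}$ with $1\le i\le I+3$, fix a maximal $1/K$-separated subset of $\N$. The balls of radius $1/K$ about its points are the {\em balls of level $K$}.

The manifold $M$ is a compact set together with finitely many cusps. So there is a set of $O(\log X)$ {\em base points} in $\H$ whose unit balls project onto a cover of the $\log X$-neighborhood of $C_1$. For each ball $B$ of level $K$ choose a base point $x_B$, and a lift $\tilde B$ in the normal bundle of a lift $\ell_B$ of $C_1$, such that the geodesic issuing from the centre of $\tilde B$ is within distance $1$ of $x_B$ at time $\log K$. Let $p_B,u_B,h_B,\omega_B,V_B$ be the data of $\ell_B$ relative to $x_B$.

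Then $h_B\asymp K$, and the normal to $\ell_B$ which points at $x_B$ is within $O(1/K)$ of $\tilde B$. Thus each pair $(x_B,\ell_B)$ comes from $O(1)$ balls of level $K$, and Lemma \ref{seplem} also holds for the balls of a given level and base point.

The tangent to $\ell_B$ at $p_B(s)$ is $(u_B+\sigma\omega_B)\cosh s$, where $\sigma=h_B\tanh s$. For $\nu\in B$, let $\sigma_B(\nu)$ be the value of $\sigma$ at the foot of its lift in $\tilde B$. There is a constant $C_*$ with $|\sigma_B(\nu)|\le C_*-1$.

Call a base point $x$ {\em thin} if more than $X^2$ elements $\gamma\in\Gamma$ move it by at most $2$. Suppose $B$ has level $K$ and $x_B=x$. For each such $\gamma$ the line $\gamma\ell_B$ has height $\asymp K$, and its normal pointing at $x$ is within $O(1/K)$ of $\gamma\tilde B$. So a given line comes from $O(1)$ pairs $(B,\gamma)$. Hence a thin base point belongs to only $O(K^dX^{-2})$ balls of level $K$.

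\subsection{Special points on a lift}
The next lemma is a quantitative form of the fact that a matrix has few eigenvalues of large multiplicity.

\begin{lem}\label{pencil}
Let $W_1,\dots,W_L\subset\R^{n+1}$ be subspaces of codimension at least $\eps n/2$, and let $\sigma_1,\dots,\sigma_L=O(1)$ be $\eta/2$-separated real numbers. Let $\mathcal Z$ be the set of $\omega$ with $|\omega|\le2$ for which some $u$ with $|u|\le2$ satisfies
\[ \dist(u+\sigma_i\omega,W_i)\le3\delta\qquad(1\le i\le L). \]
Then $\mathcal Z$ lies within $O(\eta)$ of a subspace of codimension at least $\eps n/4$.
\end{lem}

\begin{proof}
The set $\mathcal Z$ is convex and symmetric. If the claim fails, John's theorem gives orthonormal vectors $e_k$ with $\eta e_k\in\mathcal Z$ whose span has codimension less than $\eps n/4$. Let $u_k$ correspond to $\eta e_k$. Define a linear map by $Ae_k=u_k/\eta$, and $A=0$ on the orthogonal complement of the span. Then $\|A\|\ll1/\eta$.

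If $|\sigma-\sigma_i|\le\delta$, each $(A+\sigma)e_k$ is within $O(\delta/\eta)$ of $W_i$. So at least $\eps n/4$ singular values of $A+\sigma$ are $O(\delta/\eta)$, and
\[ |\det(A+\sigma)|\ll\eta^{-n-1}\delta^{\eps n/4}. \]
On the other hand, this determinant is a monic polynomial in $\sigma$ of degree $n+1$. For some $i$ at most $(n+1)/L\le\eps n/10$ of its roots are closer than $\eta/4$ to $\sigma_i$. Choose $\sigma$ within $\delta$ of this $\sigma_i$ and at distance $\gg\delta$ from every root. Then $|\det(A+\sigma)|\gg\eta^{n+1}\delta^{\eps n/10}$. The two bounds give $\eta^{9n/2}\gg\eta^{2n+2}$, which is false for large $X$.
\end{proof}

\begin{lem}\label{special}
Consider the balls of a given level $K$ and base point. After discarding $O(K^dX^{-2})$ of them, we can attach to each $B$ a set $\Sigma_B$ of at most $L$ real numbers with the following property. For every subspace $W$ of codimension at least $\eps n/2$, at most $K^dX^{-25/\eps}$ of the balls admit a $\sigma$ with
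\begin{equation}\label{catch}
|\sigma|\le C_*,\qquad\dist(\sigma,\Sigma_B)\ge\eta,\qquad\dist(u_B+\sigma\omega_B,W)\le\delta .
\end{equation}
\end{lem}

\begin{proof}
Start with every $\Sigma_B$ empty. As long as some $W$ violates the conclusion, add one $\sigma$ satisfying (\ref{catch}) to $\Sigma_B$ for each of the balls concerned. Discard a ball as soon as $\#\Sigma_B=L$. There are $O(K^d)$ balls, so this stops after $O(X^{25/\eps})$ steps.

To a discarded ball associate its $L$ subspaces and its $L$ numbers, the latter rounded to multiples of $\delta$. There are $O((X^{25/\eps}/\delta)^L)$ possibilities. By Lemmas \ref{pencil} and \ref{seplem}, each occurs for $O(K^d\eta^{\eps n/4-2})$ balls. Now use (\ref{nlarge}).
\end{proof}

We also discard all balls whose base point is thin.

\subsection{A stopping time}
By a {\em family} we mean a set $\B$ of balls with a common level $K$ and a common base point, such that
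\begin{equation}\label{family}
\eta^{-4}\le K\le\eta X^{1/2},\qquad\#\B\ll\eta^{-4}K^{d-1}.
\end{equation}
We say that $B$ {\em touches} a subspace $W$ if some unit vector of $V_B$ is within $\eta^2\delta$ of $W$. A family is {\em transverse} if every subspace of codimension at least $\eps n$ is touched by $O(K^dX^{-20/\eps})$ of its members.

\begin{prop}\label{cover}
The bundle $\N$ is covered by the balls of $O(\log X)$ families, each of which is transverse or has level $\eta X^{1/2}$.
\end{prop}

\begin{proof}
Declare all balls of level $\eta^{-1}$ {\em active}. Suppose $B$ is active of level $K=\eta^{-i}$ with $i\le I$, and was not discarded. The set of $\nu\in B$ with $\dist(\sigma_B(\nu),\Sigma_B)<2\eta$ lies in $L$ slabs of width $O(\eta/K)$. So it meets $O(\eta^{1-d})$ balls of level $K/\eta$, and we declare these active. The rest of $B$ meets $O(\eta^{-3d})$ balls of level $K'=K\eta^{-3}$. We call these {\em terminal}, and $B$ a parent of each.

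By induction there are $O(\eta^{i-1}K^d)$ active balls of level $K=\eta^{-i}$. Hence there are $O(\eta^{-4}K'^{\,d-1})$ terminal balls of level $K'$. A point of $\N$ in no terminal ball lies in a discarded ball or in an active ball of level $\eta^{-I-1}$. These are covered by $O((\eta^I+X^{-1})K_1^d)$ balls of level $K_1=\eta^{-I-3}=\eta X^{1/2}$, and this number also obeys (\ref{family}). Sorting by level and base point, we obtain $O(\log X)$ families.

It remains to show that the terminal balls $B'$ of level $K'$ with base point $x'$ form a transverse family. Suppose $B'$ touches $W$ through the unit vector $a_1u_{B'}+a_2\omega_{B'}$. If $|a_1|\le\eta$, then $\omega_{B'}$ is within $O(\eta)$ of $W$. This happens for $O(K'^{\,d}\eta^{\eps n-2})$ balls, which is acceptable by (\ref{nlarge}).

Otherwise $w=u_{B'}+(a_2/a_1)\omega_{B'}$ is within $\eta\delta$ of $W$. Take a parent $B$ and a point $\nu\in B\cap B'$ with $\dist(\sigma_B(\nu),\Sigma_B)\ge2\eta$. Let $\gamma\in\Gamma$ carry the lift of $\nu$ in $\tilde B$ to its lift in $\tilde B'$. Then $\gamma\ell_B=\ell_{B'}$. Up to a factor $1+o(1)$, the vector $w$ is the tangent to this line at a point within $O(1/(\eta K'))=O(\eta^2/K)$ of the foot of $\nu$. Thus
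\[ w=(1+o(1))\,\gamma(u_B+\sigma\omega_B),\qquad\sigma=\sigma_B(\nu)+O(\eta^2), \]
where $1+o(1)$ is a scalar. The norms $|\cdot|_{x'}$ and $|\cdot|_{\gamma x_B}$ induce the same norm on the quotient by $\R x'+\R\gamma x_B$. Therefore $B$ and $\sigma$ satisfy (\ref{catch}) for the subspace $\gamma^{-1}(W+\R x')+\R x_B$.

By Lemma \ref{special}, each pair $(x_B,\gamma)$ accounts for $O(K^dX^{-25/\eps})$ balls $B'$. The point $\gamma x_B$ is within $3\log(1/\eta)+O(1)$ of $x'$, and $x_B$ is not thin. So there are $O(X^2\eta^{-3d}\log X)$ such pairs, and the total is $O(K'^{\,d}X^{-20/\eps})$.
\end{proof}

\section{Refined estimates}\label{secest}

\subsection{A bilinear form}
List the balls of Proposition \ref{cover} in order of increasing level. Choose bump functions $0\le\psi_B\le1$, equal to $1$ on $B$ and supported on its double, and put $\chi_B=\psi_B\prod_{B'<B}(1-\psi_{B'})$. These form a partition of unity on $\N$. The number of levels is bounded and the balls of each level have bounded overlap. So at level $K$ the $j$-th derivatives of $\chi_B$ are $O(K^j)$.

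Fix a smooth $\Psi\ge0$, supported in $[\frac12,2]$, with $\sum_{j\in\Z}\Psi(2^jt)=1$ for $t>0$. Let $\nu_\alpha\in\N$ be the initial vector of $\alpha$. For a family $\B$ with level $K$ and base point $x$, let $\mu$ be the positive measure on $\R$ with
\[ S(\tau)=\int e(\tau t)\,d\mu(t)=\sum_{B\in\B}\sum_{\alpha\in\mathcal O}\chi_B(\nu_\alpha)\Psi(y_\alpha/X)\,e(\tau y_\alpha/X). \]

For a given $B$, each $\alpha$ occurring here lifts uniquely to a segment which starts in the double of $\tilde B$. This segment passes within $O(1)$ of $x$, and it ends on a lift $\ell'$ of $C_2$ of height $\asymp X/K$. In particular
\begin{equation}\label{mass}
\mu(\R)\ll(X/K)^d\,\#\B\ll\eta^{-4}X^d/K .
\end{equation}
Write $\ell'$ as $q(t)$, with $q$ its closest point to $x$, and put $\xi=Kq/X$. Then $(\xi,v)$ lies in a region
\begin{equation}\label{region}
|\xi|\ll1,\qquad|v|\ll1,\qquad\ip{\omega_B}\xi\gg1 .
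\end{equation}
We now treat $\xi$ and $v$ as free variables in such a region. By (\ref{twolines}), the value $y=y_\alpha$ and the ends $p_B(s)$, $q(t)$ of the segment are given by
\[ y=\frac12\sum_\pm\sqrt{A_\pm^2-B_\pm^2},\qquad\tanh(s\pm t)=-B_\pm/A_\pm . \]
Here $A_\pm\asymp X$ and $B_\pm\ll X/K$. The terms containing $v$ are $O(K)$, and $y$ is even in $v$. Hence $s,t\ll1/K$ and
\begin{equation}\label{phase}
\begin{gathered}
y/X=\varphi_B(\xi)+O(K^2/X^2),\\
\varphi_B(\xi)=\frac1K\sqrt{\ip{p_B}\xi^2-\ip{u_B}\xi^2}=\frac{h_B}K\ip{\omega_B}\xi+O(K^{-2}).
\end{gathered}
\end{equation}
For any line $\ell'$ in the region, the common perpendicular passes within $O(1)$ of $x$. Its initial vector is determined by $s$ and by its component orthogonal to $x$, $p_B$ and $u_B$. That component equals the corresponding component of $q(t)/\sqrt{y^2-1}$, and so is $O(1/K)$. The formulas show that all these estimates persist under differentiation in $\xi$ and $v$.

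Call $a_B(\xi,v,\tau)$ an {\em amplitude} if it is supported in a region (\ref{region}) and its derivatives of each order in $(\xi,v)$ are $O(1)$. In $\tau$ it need only be measurable. What we have shown is that, for $0<\tau\le2X^{3/2}/K$,
\[ S(\tau)=\sum_{\ell'}\sum_{B\in\B}a_B(\xi,v,\tau)\,e(\tau\varphi_B(\xi)) \]
for some amplitudes $a_B$, where $\ell'$ runs over the lifts of $C_2$ of height $\asymp X/K$.

Let $1\le T\le X^{3/2}/K$, and let $\beta$ be either Lebesgue measure on $[T,2T]$ or a unit mass at a point of this interval. Absorbing the argument of $S(\tau)$ in the amplitudes, we have
\[ \int|S|\,d\beta=\sum_{\ell'}F(\xi,v),\qquad F=\sum_{B\in\B}\int a_B\,e(\tau\varphi_B)\,d\beta(\tau). \]
Apply H\"older's inequality with an even exponent $m$. Then apply Sobolev's inequality on balls of radius $1/T$ in $\xi$ and radius $1$ in $v$. The operators $T^{-1}\partial_\xi$ and $\partial_v$ only change the amplitudes, and Lemma \ref{seplem} bounds the overlap of the balls. This gives
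\begin{equation}\label{holder}
\Big(\int|S|\,d\beta\Big)^m\ll\Big(\frac XK\Big)^{d(m-1)}T^{d+2}\Big(1+\frac X{KT}\Big)^d\sup\int|F|^m\,d\xi ,
\end{equation}
where the supremum is over $v$ and finitely many choices of amplitudes.

\subsection{Intermediate frequencies}

\begin{prop}\label{middle}
For every family, $S(\tau)\ll X^{d-3}$ when $\eta^{-1}\le\tau\le\eta X$.
\end{prop}

\begin{proof}
Take $m=2$ and $T=\tau$. Suppose $|\omega_B-\omega_{B'}|\ge1/K$. By (\ref{phase}) and the normalization $\ip x\omega=1$, the gradient of $\varphi_B-\varphi_{B'}$ is $\gg|\omega_B-\omega_{B'}|$, while its higher derivatives are $O(K^{-2})$. So this pair contributes $O((\tau|\omega_B-\omega_{B'}|)^{-2n})$ to $\int|F|^2d\xi$. By Lemma \ref{seplem}, $\int|F|^2d\xi\ll K^d(1+K/\tau)^d$. Then (\ref{holder}) gives
\[ |S(\tau)|^2\ll X^{2d}\tau^2\Big(\frac\tau X+\frac KX+\frac1K+\frac1\tau\Big)^d\ll X^{2d+2}\eta^d , \]
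and (\ref{nlarge}) completes the proof.
\end{proof}

\subsection{Counting linear relations}
Call $(B_1,\dots,B_m)\in\B^m$ {\em dependent} if $|\sum\lambda_i\omega_{B_i}|\ll K^{-2}$ for some real numbers with $|\lambda_i|\asymp1$. The implied constants here are arbitrary but fixed.

\begin{lem}\label{deplem}
Let $m\le n/2$ be even and $H=\eta^{-4}K^{d-1}$. There are $O(\eta^{-m}H^mK^{17-d})$ dependent $m$-tuples in a family of level $K$.
\end{lem}

\begin{proof}
Put $\Phi(\zeta)=H^{-1}\sum_Be(\ip{\omega_B}\zeta)$, and call $\zeta$ {\em large} if $|\Phi(\zeta)|\ge K^{-2}$. The $\omega_B$ are bounded, and any ball of radius $1/K$ contains $O(1)$ of them. By the large sieve, the integral of $|\Phi|^2$ over a ball of radius $O(K)$ is $O(K^{n+1}/H)=O(K^3)$, and so is its sum over any $1$-separated subset of that ball. Hence
\begin{equation}\label{sparse}
\text{the large $\zeta$ in a ball of radius $O(K)$ lie in $O(K^7)$ unit balls.}
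\end{equation}

Let $g\ge0$ be smooth and even, with compact support not containing $0$, and equal to $1$ near all allowed values of the $\lambda_i$. Put
\[ D(\xi)=\int g(\lambda/K^2)\,\Phi(\lambda\xi)\,d\lambda . \]
Take a smooth $\Omega\ge0$, supported in the unit ball, with $\hat\Omega\ge0$ and with $\hat\Omega\gg1$ on a large fixed ball. In the expansion of $\int D^m\Omega\,d\xi$ every tuple contributes a nonnegative amount, and a dependent tuple contributes $\gg H^{-m}$. So it suffices to prove
\begin{equation}\label{Dmom}
\int_{|\xi|\le1}|D|^m\,d\xi\ll\eta^{-m}K^{17-d}.
\end{equation}

Let $k(t)=\big(\frac{\sin\pi t}{\pi t}\big)^2+\big(\frac{\cos\pi t}{\pi(t+1/2)}\big)^2$. Then $k(t)\asymp(1+t^2)^{-1}$, and $\hat k$ is supported in $[-1,1]$. Define
\[ R_\rho(\xi)=\frac1{H\rho}\sum_Bk\Big(\frac{\ip{\omega_B}\xi}\rho\Big)=\int\hat k(\rho\lambda)\,\Phi(\lambda\xi)\,d\lambda . \]
We have $|D|\ll R_{K^{-2}}$, and $R_\rho\ll(\rho'/\rho)R_{\rho'}$ if $\rho\ll\rho'$. Also $R_\rho$ changes by a bounded factor on a ball of radius $O(\rho)$. We claim that
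\begin{equation}\label{Rmom}
\int_{|\xi|\le3}R_\rho^m\,d\xi\ll\eta^{-m}\qquad(\rho\gg1/K).
\end{equation}
To see this, expand the power. An index $i$ for which $\omega_{B_i}$ is at least $\eta$ from the span of its predecessors contributes a factor $O(1/(H\eta))$, by integration in Gram--Schmidt coordinates. There are $O(H)$ choices for such a $B_i$. Any other index contributes $O(K/H)$ trivially, but has only $O(K^d\eta^{n/2-2})=O(H/K)$ choices. This proves (\ref{Rmom}).

If $\lambda\xi$ is not large for any $\lambda$ with $g(\lambda/K^2)\ne0$, then $D(\xi)\ll1$. Such $\xi$ contribute $\ll\int_{|\xi|\le1}D^2\ll K^4/H\le K^{5-d}$ to (\ref{Dmom}).

For any other $\xi$ there is a $\lambda_2\asymp K^2$ with $\lambda_2\xi$ large. Let $\lambda_1$ be the least $\lambda\ge K$ with $\lambda\xi$ large. We treat separately each dyadic range $\lambda_1\asymp\Lambda$, where $K\le\Lambda\ll K^2$. Split the integral for $R_{1/\lambda_1}$ with a smooth cutoff which is $1$ for $|\lambda|\le K$ and $0$ for $|\lambda|\ge2K$. The low part is $O(R_{1/K})$. The high part is $O(1)$, by the choice of $\lambda_1$. Therefore
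\begin{equation}\label{Dsize}
|D(\xi)|\ll\frac{K^2}\Lambda\big(R_{1/K}(\xi)+1\big)\ll\Big(\frac{K^2}\Lambda\Big)^2\big(R_{K/\Lambda}(\xi)+1\big).
\end{equation}
Now confine $\xi$ to a ball of radius $K/\Lambda$, and fix the integer parts of $\lambda_1$ and $\lambda_2$, in one of $O(K^4)$ ways. By (\ref{sparse}) applied to $\lambda_1\xi$, the point $\xi$ lies in one of $O(K^7)$ balls of radius $1/\Lambda$. Within each of these, (\ref{sparse}) applied to $\lambda_2\xi$ leaves $O(K^7)$ balls of radius $K^{-2}$. So the $\xi$ in question fill a proportion $O(K^{17-n}(\Lambda/K^2)^{n+1})$ of the original ball. Since $2m\le n$, (\ref{Rmom}) and (\ref{Dsize}) bound their total contribution by $O(\eta^{-m}K^{17-n})$. Summing over $\Lambda$ gives (\ref{Dmom}).
\end{proof}

\subsection{High frequencies}

\begin{prop}\label{high}
For a transverse family of level $K$, and $\eta X\le T\le X^{3/2}/K$,
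\[ \sup_{T\le\tau\le2T}|S(\tau)|\ll X^{d-1+O(\eps)}T^{1/2},\qquad
\int_T^{2T}|S(\tau)|\,d\tau\ll X^{d-2+O(\eps)}T^{3/2}. \]
\end{prop}

\begin{proof}
Put $j=1$ if $\beta$ is a unit mass and $j=2$ if it is Lebesgue measure. Let $m$ be the largest even integer not exceeding $(1-\eps)n/j$. Put $U=T/K^2$, so that $U\ge\eta^{-1}$.

We first make the phase linear. For $r=O(1)$ let
\[ w_B(r)=\frac1Kp_B\Big(\frac rK\Big)=\frac{h_B}K\cosh\Big(\frac rK\Big)\omega_B+\frac1K\sinh\Big(\frac rK\Big)u_B=\frac{h_B}K\omega_B+O(K^{-2}). \]
In the region (\ref{region}) we have $\ip{w_B(r)}\xi=\varphi_B(\xi)\cosh((r-r_0)/K)$, where $r_0=r_0(\xi)$ is bounded together with its derivatives. Let $\psi\in C_c^\infty(\R)$ equal $1$ near the range of $r_0$. Stationary phase gives
\[ \int\psi(r)\,e(\tau\ip{w_B(r)}\xi)\,dr=U^{-1/2}b_B(\xi,\tau)\,e(\tau\varphi_B(\xi)), \]
where $|b_B|\gg1$ and $b_B$ has bounded derivatives in $\xi$. So $a_B/b_B$ is again an amplitude. Substitute this in $F$, expand $|F|^m$ and integrate by parts in $\xi$. We find
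\begin{equation}\label{expand}
\int|F|^m\,d\xi\ll1+U^{m/2}J,\qquad
J=\sum_{B_1,\dots,B_m}\mathrm{meas}\Big\{\Big|\sum_i(-1)^i\tau_iw_{B_i}(r_i)\Big|\le\frac1\eta\Big\}.
\end{equation}
The measure is $\prod d\beta(\tau_i)\,dr_i$, with each $r_i$ in a fixed interval. We will show that
\begin{equation}\label{Jbound}
J\ll X^{O(\eps m)}U^{-m}K^{(d-1)m-d}.
\end{equation}

Let $W_i$ be the span of $w_{B_1}'(r_1),\dots,w_{B_{i-1}}'(r_{i-1})$ if $j=1$, and of $V_{B_1},\dots,V_{B_{i-1}}$ if $j=2$. In either case its codimension is at least $\eps n$. Call $i$ {\em regular} if $B_i$ does not touch $W_i$. Fix the $r_i$ and choose the $B_i$ in turn. By transversality, only $O(K^{dm}X^{-20m})$ tuples have $\eps m$ or more irregular indices. These contribute $O(T^mK^{dm}X^{-20m})$ to $J$. This is acceptable, since $TUK\le X^3$ and $K^d\le X^{2m}$.

Next we show that, for a fixed tuple, the parameters with fewer than $\eps m$ irregular indices contribute
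\begin{equation}\label{onetuple}
O(X^{O(\eps m)}U^{-m}).
\end{equation}

Suppose $j=2$. The map $(\tau,r)\mapsto\tau w_B(r)\in V_B$ is injective, with Jacobian $\asymp U$. Let $i$ be regular, and reduce the inequality in (\ref{expand}) modulo $W_i$. Once the later terms are known, this confines $\tau_iw_{B_i}(r_i)$ to a set of diameter $O(1/(\eta^3\delta))$. So, choosing the terms from last to first, a regular index contributes $O((\eta^3\delta)^{-2}U^{-1})$ and any other index $O(T)$. This gives (\ref{onetuple}).

Suppose $j=1$. Fix the set of regular indices, say $m'$ in number, and the $r_i$ for the other indices. Consider the sum in (\ref{expand}) as a function of the remaining $m'$ variables. We have $\tau w_B'(r)\in V_B$ and $|\tau w_B'(r)|\asymp U$. So wherever these indices are regular, the Jacobian is $\gg(\eta^2\delta U)^{m'}$. By the Cauchy--Binet formula, at each such point the same bound holds after projection to some $m'$ coordinates. Each projected map is a Laurent polynomial of bounded degree in the $e^{r_i/K}$, so by B\'ezout's theorem each of its values has $O(1)$ nondegenerate preimages. A change of variables now bounds the measure by $O((\eta^3\delta U)^{-m'})$. Again we have (\ref{onetuple}).

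Finally we count the tuples which contribute at all. Since $1/(\eta T)\le K^{-2}$, they satisfy
\[ \sum_i(-1)^i\frac{\tau_ih_{B_i}}{TK}\,\omega_{B_i}=O(K^{-2}). \]
If $j=1$, the $\tau_i$ are fixed, and $B_1,\dots,B_{m-1}$ leave $O(1)$ choices for $B_m$. If $j=2$, we apply Lemma \ref{deplem}. In both cases there are $O(X^{O(\eps m)}K^{(d-1)m-d})$ tuples, and (\ref{Jbound}) follows.

Thus $\int|F|^md\xi\ll X^{O(\eps m)}T^{-m/2}K^{d(m-1)}$. Since $KT\ge X$, (\ref{holder}) gives
\[ \int|S|\,d\beta\ll X^{d+O(\eps)}\,T^{-\frac12+\frac2m}\Big(\frac TX\Big)^{d/m}\ll X^{d+O(\eps)}\,T^{-1/2}\Big(\frac TX\Big)^j . \qedhere\]
\end{proof}

\subsection{The main result}
We can now put the three ranges of frequencies together.

\begin{thm}\label{thm1}
There is an absolute constant $C$ with the following property. Let $M$ be an orientable hyperbolic manifold of finite volume and dimension $n\ge C$, and let $C_1$, $C_2$ be primitive closed geodesics on $M$. Then, as $X\to\infty$,
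\[ E(X)\ll X^{n-\frac73+Cn^{-1/5}},\qquad
\Big(\frac1X\int_X^{2X}|E(y)|^2\,dy\Big)^{1/2}\ll X^{n-\frac52+Cn^{-1/5}}. \]
\end{thm}

\begin{proof}
Take $\eps=(C_0/n)^{1/5}$. Let $\kappa(t)=\eta^{-1}\kappa_0(t/\eta)$, where $\hat\kappa_0\in C_c^\infty(\R)$ is real and even and equals $1$ on $[-1,1]$. For the measure $\mu$ of a family put $\mu_0=\mu*\kappa$. By (\ref{mass}), $\mu_0$ has density $O(\eta^{-5}X^d/K)$.

Let $\theta$ be the indicator function of $[0,\infty)$. For any $T_1>0$, Beurling's construction (see \cite{Vaa}) gives functions $\theta^-\le\theta\le\theta^+$ with $\|\theta^\pm-\theta\|_1\le1/T_1$ whose Fourier transforms are supported in $[-T_1,T_1]$. Away from $0$ these transforms are therefore $O(1/|\tau|)$. Put $f^\pm=(\mu-\mu_0)*\theta^\pm$. Since $\mu$ is positive,
\[ |(\mu-\mu_0)*\theta|\le|f^+|+|f^-|+O\Big(\frac{\eta^{-5}X^d}{KT_1}\Big). \]
By Fourier inversion and Plancherel's theorem,
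\[ \|f^\pm\|_\infty\ll\int_{1/\eta}^{T_1}|S(\tau)|\frac{d\tau}\tau,\qquad
\|f^\pm\|_2^2\ll\int_{1/\eta}^{T_1}|S(\tau)|^2\frac{d\tau}{\tau^2}. \]
The range $\tau\le\eta X$ is negligible, by Proposition \ref{middle}.

If $K=\eta X^{1/2}$, take $T_1=\eta X$. Then $(\mu-\mu_0)*\theta\ll X^{d-3/2+O(\eps)}$ everywhere.

Otherwise the family is transverse, and we use Proposition \ref{high} on dyadic intervals. First take $T_1=\min(X^{4/3},X^{3/2}/K)$. This gives
\[ (\mu-\mu_0)*\theta\ll X^{d+O(\eps)}\Big(\frac{T_1^{1/2}}{X^2}+\frac1{KT_1}\Big)\ll X^{d-4/3+O(\eps)}. \]
Then take $T_1=X^{3/2}/K$. The product of the two bounds in Proposition \ref{high} is $X^{2d-3+O(\eps)}T^2$. Hence $(\mu-\mu_0)*\theta$ has norm $O(X^{d-3/2+O(\eps)})$ in $L^2[\frac12,2]$.

Now sum over the families. The sum of the functions $\mu_0*\theta$ at a point $Y$ is $\sum_\alpha f(y_\alpha/X)$, where $f(t)=\Psi(t)\,(\theta*\kappa)(Y-t)$. Since $\|f\|_{C^{10}}\ll\eta^{-10}$, Proposition \ref{smooth} evaluates this with error $O(X^{d-3/2+\eps})$. In the resulting integral against $dN_0$ we may replace $\theta*\kappa$ by $\theta$ with a negligible error, because $\Psi(t)t^{s_j-1}$ is smooth and $\hat\kappa=1$ on $[-1/\eta,1/\eta]$. Consequently
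\[ E_X(Y)=\int_{y\le XY}\Psi(y/X)\,dE(y) \]
is $O(X^{d-4/3+O(\eps)})$, and has norm $O(X^{d-3/2+O(\eps)})$ in $L^2[\frac12,2]$. It vanishes for $Y\le\frac12$, and for $Y\ge2$ it is $O(X^{d-3/2})$ by Proposition \ref{smooth}. Since $E(y)=\sum_jE_{2^j}(y/2^j)$, the theorem follows.
\end{proof}

\section{Arithmetic examples}\label{secex}

To bound $E$ from below we show that it correlates with $e(y)$. The idea of testing a remainder against one of its frequencies goes back to Hardy's work on the divisor problem.

We use two theorems of Siegel \cite{Sie1}, \cite{Sie2}. Let $2k$ be a multiple of $8$, and let $T$ be a positive definite half-integral $2\times2$ matrix. Average the number of representations of $T$ over the even unimodular positive definite lattices of rank $2k$, with weights inversely proportional to the orders of their automorphism groups. The result is
\begin{equation}\label{siegel}
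c_k(\det T)^{k-3/2}\sum_Rr(R)^{-k}e(\mathrm{tr}\,TR),\qquad c_k\ne0 .
\end{equation}
Here $R$ runs over the symmetric rational matrices modulo $1$, and $r(R)$ is the product of the denominators of the elementary divisors of $R$. The matrix $r(R)R$ is integral, so at most $r^3$ terms have $r(R)=r$.

\begin{thm}\label{thm2}
For every sufficiently large $n\equiv1\pmod8$ there is a noncompact arithmetic hyperbolic $n$-manifold with closed geodesics $C_1$, $C_2$ such that
\[ \limsup_{X\to\infty}X^{-(n-\frac52)}\cdot\frac1X\int_X^{2X}|E(y)|\,dy>0 . \]
\end{thm}

\begin{proof}
Embed $\mathfrak o=\Z[\frac{1+\sqrt5}2]$ in $\R^2$, with the norm form $Q(z)=z_1z_2$. Let $\Lambda$ be an even unimodular positive definite lattice of rank $d=2k$, with form $Q_\Lambda(\lambda)=\frac12\lambda\cdot\lambda$. Then $Q-Q_\Lambda$ has signature $(1,n)$ on $\mathfrak o\oplus\Lambda$. Let $\Gamma$ be a torsion-free subgroup of finite index in its orthogonal group, preserving $\H$ and its orientation. The plane of $\mathfrak o$ gives a closed geodesic $C_1$.

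Consider the isometric embeddings $\iota:\mathfrak o\to\mathfrak o\oplus\Lambda$ which preserve the positive cone. They form finitely many $\Gamma$-orbits \cite[Theorem 6.9]{BH}. Each spans a lift of a closed geodesic, since a power of the fundamental unit acts on its image through an element of $\Gamma$. The first component $g$ of $\iota$ lies in the lattice $\mathcal E=\mathrm{End}_\Z(\mathfrak o)\subset M_2(\R)$. If the line of $\iota$ is disjoint from that of $\mathfrak o$, the entries of $g$ are positive, and we write
\[ g=\begin{pmatrix}ae^s&be^t\\be^{-t}&ae^{-s}\end{pmatrix},\qquad y=a+b,\qquad c=a-b . \]
The diagonal entries are conjugate elements of $\mathfrak o/\sqrt5$, as are the other two. The inner product of $(e^{s'},e^{-s'})$ with $\iota(e^{t'},e^{-t'})$ is $a\cosh(s'-t'-s)+b\cosh(s'+t'-t)$. So $y$ is the hyperbolic cosine of the distance between the two lines.

For a given $g$, the embeddings correspond to the representations by $\Lambda$ of the form $T_g(z)=Q(gz)-Q(z)$. Its determinant is a positive constant times $(y^2-1)(1-c^2)$.

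The totally positive units act on both sides of $g$. They translate $(s,t)$ by a lattice containing $l\Z^2$, for some $l>0$. Choose a nonnegative $\chi\in C_c^\infty(\R)$ with $\chi(0)>0$ and $\sum_j\chi(s+jl)=1$. Put
\[ f(y)=\Psi(y/X)\Big(\frac{X^2}{y^2-1}\Big)^{k-3/2}e(-y), \]
and let $\mathcal S$ be the weighted average over $\Lambda$ of $\sum_\iota\chi(s)\chi(t)f(y)$. Then $\mathcal S$ is a fixed linear combination of the integrals $\int f\,dN$ for finitely many triples $(M,C_1,C_2)$. For each of these $\int f\,dN_0=O(1)$, and $\int f\,dE\ll\int_{X/2}^{2X}|E|\,dy$. So it suffices to prove $|\mathcal S|\gg X^{d-1/2}$.

Suppose first that $T_g$ is singular. Then $|c|=1$, so $y=|a^2-b^2|\in\frac15\Z$. By the divisor bound there are $O(X^{1+o(1)})$ such $g$ in our sum. Each $T_g$ has rank one and size $O(X^2)$, so has $O(X^{d-2})$ representations. These terms are negligible. By (\ref{siegel}), the others give a nonzero constant times $X^{d-3}\mathcal S'$, where
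\begin{gather*}
\mathcal S'=\sum_Rr(R)^{-k}\sum_{g\in\mathcal E}e(\mathrm{tr}\,T_gR)\,w(g),\\
w(g)=\chi(s)\chi(t)\Psi(y/X)(1-c^2)_+^{k-3/2}e(-y).
\end{gather*}
We must show $|\mathcal S'|\gg X^{5/2}$.

The factor $e(\mathrm{tr}\,T_gR)$ is periodic modulo $r\mathcal E$, where $r=r(R)$. By Poisson summation, the inner sum is a fixed constant times a sum of Fourier transforms of $w$ over $r^{-1}\mathcal E^*$, where $\mathcal E^*$ is the dual lattice. The coefficients have modulus at most $1$, and equal $1$ when $R=0$. A frequency has the form $g\mapsto aA(s)+bB(t)$. Here $A(s)=A_1e^s+A_2e^{-s}$, where $A_1$, $A_2$ are conjugate elements of $\Q(\sqrt5)$ with denominator $O(r)$, and likewise for $B$. Up to a constant, its transform is
\begin{equation}\label{transform}
\iint\Psi(y/X)e(-y)(1-c^2)_+^{k-3/2}J_A(a)J_B(b)\,ab\,dy\,dc ,
\end{equation}
where $J_A(a)=\int\chi(s)e(aA(s))\,ds$.

The function $w$ has bounded derivatives up to order $k-2$, and its support has volume $O(X^3)$. So for large $k$ we may assume that $r$ and the frequency are at most $X^{1/100}$. For $A\ne0$, stationary phase gives
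\[ J_A(a)=\chi(s_A)\,|aA_*|^{-1/2}\,e\big(aA_*+\tfrac18\mathrm{sgn}A_*\big)+O(X^{-7/5}), \]
where the main term is present only if $A(s)=A_*\cosh(s-s_A)$. Hence the frequencies with $A\ne0$ and $B\ne0$ contribute $O(X^{2.1})$ in all. So do the error terms just displayed, and the frequency $0$ is negligible.

Suppose $A\ne0$ and $B=0$. Since $A_*^2$ is rational with denominator $O(r^2)$, the integral over $y$ is negligible unless $A_*=2$. In that case (\ref{transform}) equals $(c_k'+o(1))\chi(s_A)X^{5/2}$, where $c_k'$ is a nonzero multiple of
\[ \int_{-1}^1(1-c^2)^{k-3/2}\cos(2\pi c)\,dc . \]
This integral is positive for large $k$. The frequencies with $A=0$ and $B\ne0$ behave in the same way, with the same $c_k'$.

The frequency $\mathrm{tr}\,g=2a\cosh s$ belongs to $\mathcal E^*$. So the term $R=0$ contributes at least $\chi(0)$ to the coefficient of $c_k'X^{5/2}$. Every other $R$ has $O(r^2)$ relevant frequencies. Together these contribute $O(\sum_{r\ge2}r^{5-k})$, with an implied constant independent of $k$. For large $k$ this is less than $\chi(0)/2$, and so $|\mathcal S'|\gg X^{5/2}$.
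\end{proof}

\end{document}
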